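# Infinitely many solutions of the Brezis–Nirenberg problem on convex domains in dimensions 4, 5 and 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brezis–Nirenberg problem on any smooth bounded convex domain in $\mathbb R^N$ has infinitely many sign-changing solutions, with unbounded energy. This holds for every $\lambda>0$ if $N=6$, and for every $\lambda>0$ except possibly some higher Dirichlet eigenvalues if $N=4,5$. No symmetry is assumed. The solutions are long chains of bubbles of alternating sign along a diameter of the domain.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain, $\lambda>0$ and $p=\frac{N+2}{N-2}$. The Brezis–Nirenberg problem [BN] is
$$-\Delta u=\lambda u+|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
Its solutions are the critical points in $H^1_0(\Omega)$ of
$$J(u)=\frac12\int_\Omega(|\nabla u|^2-\lambda u^2)-\int_\Omega F(u),\qquad F(u)=\frac{|u|^{p+1}}{p+1}.$$

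### Known results

For $N\ge7$, Devillanova and Solimini [DS] proved that (1) has infinitely many solutions for every $\Omega$ and every $\lambda>0$. Schechter and Zou [SZ] obtained infinitely many sign-changing ones. The compactness theorem behind these results fails for $N\le6$.

For $N=4,5,6$, infinitely many solutions were known, to my knowledge, only on symmetric domains (Fortunato–Jannelli [FJ]). Without symmetry, the known lower bounds are finite:

- Cerami, Fortunato and Struwe [CFS] find one pair of solutions for each eigenvalue in an interval of fixed length above $\lambda$.
- Clapp and Weth [CW] find at least $(N+1)/2$ pairs if $\lambda$ is not an eigenvalue, and $(N+2)/2$ pairs if $\lambda<\lambda_1$. Chen, Shioji and Zou [CSZ] extend the first bound to eigenvalues when $N\geq5$.
- He, Liu, Wei and Wu [HLWW] recently obtained a sign-changing solution for $N=4$ and every $\lambda>0$.

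The multi-bubble solutions of [PRV1, PRV2] have a fixed number of bubbles and require $\lambda$ to be small in terms of that number. For $N=3$, Sun, Wei and Yang [SWY] constructed infinitely many solutions in the ball for every $\lambda>0$.

Li, Vaira, Wei and Wu [LVWW, Open question 2] ask whether (1) has infinitely many sign-changing solutions of arbitrarily large energy, for every $\lambda>0$, on a general domain, assumed convex if necessary. Their Open question 4 asks for infinitely many sign-changing solutions on general domains when $N\le6$.

### New results

A *chord* is a pair $z=(P,Q)$ of distinct points of $\partial\Omega$ whose open segment lies in $\Omega$. Put $L(z)=|P-Q|$. An *extremal family* is a nonempty compact set $\mathcal S$ of chords, all of the same length $L_0$, such that either $L<L_0$ or $L>L_0$ on the rest of a neighbourhood of $\mathcal S$ in $\partial\Omega\times\partial\Omega$. These chords are orthogonal to $\partial\Omega$ at both ends. They need not be isolated or nondegenerate.

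Let $\beta$ be the energy of the standard bubble on $\mathbb R^N$.

**Theorem 1.** *Let $N\in\{4,5,6\}$ and $\lambda>0$, and suppose that $\Omega$ has an extremal family $\mathcal S$. If $N\in\{4,5\}$, assume also:*

*(E) no Dirichlet eigenfunction of $-\Delta$ with eigenvalue $\lambda$ vanishes identically on a chord of $\mathcal S$.*

*Then for every large integer $m$, problem (1) has a sign-changing solution $u_m$ with $J(u_m)=m\beta+o(1)$.*

**Corollary 2.** *Suppose that $\Omega$ is convex, or that $\partial\Omega$ is disconnected. Then (1) has infinitely many sign-changing solutions, with energies tending to infinity,*

- *for every $\lambda>0$, if $N=6$;*
- *for every $\lambda\in(0,\infty)\setminus\{\lambda_2,\lambda_3,\dots\}$, if $N=4$ or $5$.*

*Proof.* If $\Omega$ is convex, take the pairs at distance $\operatorname{diam}\Omega$. If $\partial\Omega$ is disconnected, take the shortest segments from one component to the rest of the boundary. They lie in $\Omega$ by the Jordan–Brouwer theorem. Condition (E) is vacuous off the spectrum, and it holds at $\lambda_1$ because the first eigenfunction is positive. ∎

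This answers the convex case of Open question 2 completely for $N=6$, and outside a discrete set of $\lambda$ for $N=4,5$. I do not settle the cases where (E) fails, domains with no extremal family, or $N=3$.

### Method and credit

The starting point is the necklace of [SWY]. There $\lambda$ is fixed, the number of bubbles is the large parameter (an idea of Wei and Yan [WY]), and the repulsion between neighbours of opposite sign balances the term $\lambda u$. In dimension three this balance requires a fast-decaying nodal bubble. For $N\ge4$ the standard bubble suffices.

In [SWY], odd reflections of the ball reduce the necklace to a single bubble. We straighten the necklace and wedge it between two boundary points. Odd reflection at its two ends makes it approximately periodic, but no exact symmetry remains, so all $m(N+1)$ parameters must be solved for. The main new fact is that the alternating chain is nondegenerate, uniformly in $m$, in a norm that measures strain rather than displacement (Lemma 5).

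Chains of spikes appear in subcritical problems in [AMW, ACP]. The reduction follows the usual scheme [R], with estimates uniform in $m$. The last step is a Ważewski–Conley argument.

## 2. Notation and Green functions

Put $s=N-2$. Since $2\le p\le3$, the function $F''$ is locally Lipschitz. Write $\|u\|=\|\nabla u\|_2$, and $\|\cdot\|_*$ for the dual norm. Constants $c,C>0$ are independent of $m$, and $o(\cdot)$ refers to $m\to\infty$.

The bubble of scale $\mu$ and *charge* $q$ is
$$U_\mu(x)=q\,(\mu^2+|x|^2)^{-s/2},\qquad q=(Ns)^{s/4}\mu^{s/2}.$$
Scales and charges are always related in this way. We have $-\Delta U_\mu=U_\mu^p$ and $\beta=\frac1N\int U_1^{p+1}$. By [R, BE], the kernel of $-\Delta-pU_1^{p-1}$ in $D^{1,2}(\mathbb R^N)$ is spanned by $Z_0=\partial_\mu U_\mu|_{\mu=1}$ and $Z_l=-\partial_lU_1$, $1\le l\le N$.

Let $\mathcal N=\ker(-\Delta-\lambda)\subset H_0^1$, with the $L^2$ norm $|\cdot|$. Let $\Pi$ be the $L^2$ projection onto $\mathcal N$, with smooth kernel $\Pi(x,x')$. The operator $T=-\Delta-\lambda+\Pi$ is invertible. If $\lambda$ is not an eigenvalue, all terms below involving $\Pi$ or $w\in\mathcal N$ vanish.

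Let $\omega=s|S^{N-1}|$. Let $G$ and $G_0$ be the Dirichlet Green functions of $T$ and $-\Delta$, with source $\omega\delta$. Both are symmetric and satisfy the standard bounds $O(|x-x'|^{-s})$, with gradient $O(|x-x'|^{-s-1})$. Their difference $D=G-G_0$ solves $-\Delta D=\lambda G-\omega\Pi$. Convolving the bounds gives
$$|D|+|\nabla D|\le C|x-x'|^{1-s}. \tag{2}$$

Let $\Gamma(R)=R^{-s}+\Gamma_1(R)$ be the radial Bessel solution of $(-\Delta-\lambda)\Gamma=\omega\delta_0$. For small $R$ and $j\ge0$ we have $|\Gamma_1^{(j)}|\le CR^{4-N-j}$, except that $|\Gamma_1|\le C|\log R|$ when $N=4$. Put
$$H=\Gamma(|x-x'|)-G,\qquad H_0=|x-x'|^{-s}-G_0 .$$
Then $-\Delta_xH=-\Delta_x(H-H_0)=\lambda H+\omega\Pi$.

Fix $r=L_0/(100m)$. If $|x-x'|\le4r$ and both points are at distance at least $6r$ from $\partial\Omega$, then
$$|H|+m^{-1}|\nabla H|\le Cm^s,\qquad |H-H_0|+|\nabla(H-H_0)|\le Cm^{s-1}. \tag{3}$$
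Indeed, the bounds hold on the sphere $|x-x'|=4r$, by the above and $H-H_0=\Gamma_1-D$. The maximum principle on small balls, applied to these functions and their $x$-derivatives, extends them inside. Symmetry gives the $x'$-derivatives.

## 3. A reduction uniform in the number of bubbles

Put $\sigma_i=(-1)^i$. A *configuration* consists of charges $q_i$ and centres $x_i$, $1\le i\le m$, and a function $w\in\mathcal N$. We require
$$|x_i-x_j|>8r|i-j|\ \ (i\neq j),\qquad \operatorname{dist}(x_i,\partial\Omega)>8r,\qquad q_i\asymp q,\qquad |w|\le C\bar w. \tag{4}$$
Here $q$ is a reference charge with scale $\mu$. The range of $\mu$ and the definition of $\bar w$ are given in the table. It also lists the orders of magnitude of
$$\tau=qm^s,\qquad \varepsilon=q\tau\asymp(m\mu)^s,\qquad \eta=m\varepsilon\log m+\bar w^{\,p}.$$

| $N$ | range of $\mu$ | $\bar w$ | $\tau$ | $\varepsilon$ | $\eta$ |
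|---|---|---|---|---|---|
| 4 | $\log(1/\mu)\asymp m^2$ | $\tau/\sqrt m$ | $m^2\mu$ | $m^2\mu^2$ | $m^3\mu^2\log m$ |
| 5 | $\mu\asymp m^{-3}$ | $\tau/\sqrt m$ | $m^{-3/2}$ | $m^{-6}$ | $m^{-14/3}$ |
| 6 | $\mu\asymp m^{-2}$ | $m^{-3/2}\log m$ | $1$ | $m^{-4}$ | $m^{-3}\log^2m$ |

In each case
$$m^{3/2}(m\mu)^N\log(1/\mu)=o(\mu^2),\qquad m^{\frac2N-\frac12}\mu^{-1}\eta^2=o(\mu^2). \tag{5}$$

Dots denote first variations of a configuration. A variation is *admissible* if
$$|\dot q_i|\le Cq,\qquad |\dot x_i|\le Cm^{-1/2},\qquad |\dot w|\le C\bar w.$$
A function of the configuration is *negligible* if it and its admissible variations are $o(\mu^2)$, uniformly.

**Proposition 3.** *For large $m$, each configuration determines a sign-changing function $u\in H_0^1$, with $C^1$ dependence, such that $f=J(u)+\frac12|\Pi u-w|^2$ has the following properties.*

*(a) At a critical point of $f$, the function $u$ solves (1) and $f=J(u)$.*

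*(b) Up to a negligible term,*
$$f=m\beta-\omega\sum_i\Theta(q_i)+\frac\omega2I-\omega\sum_i\sigma_iq_iw(x_i), \tag{6}$$
*where*
$$I=\sum_iq_i^2H(x_i,x_i)-\sum_{i\ne j}\sigma_i\sigma_jq_iq_jG(x_i,x_j).$$
*Here $\Theta(0)=0$ and $\Theta'(q)=qk(q)$, with*
$$k(q)=\tfrac\lambda2\log(1/q)+k_m\quad(N=4),\qquad k(q)=c_0q^{4/s-2}\quad(N=5,6),$$
*for constants $k_m=O(\log m)$ and $c_0=c_0(N,\lambda)>0$.*

*(c) If $N=6$ and $|w|=\bar w$, then $\langle\nabla_wf,w\rangle<0$.*

### Step 1. One bubble

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,\infty)$. With $U=U_\mu$ and $B=B_r(0)$, set
$$V=q\,\Gamma\Big(\sqrt{|x|^2+\mu^2\chi(|x|/r)}\Big),\qquad \rho=(-\Delta-\lambda)V,\qquad v=V-U,\qquad Y=V-q\Gamma(|x|).$$
Both $\rho$ and $Y$ are supported in $B$, and $|Y|\le Cq\min(|x|^{-s},\mu^2|x|^{-N})$. Hence
$$\rho=\omega q\delta_0+(-\Delta-\lambda)Y,\qquad \|Y\|_1+\|q\partial_qY\|_1\le Cq\mu^2\log(1/\mu). \tag{7}$$

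For $|x|\le r/3$, put $R^2=|x|^2+\mu^2$. Then $v=q\Gamma_1(R)$, and the radial equation for $\Gamma$ gives
$$\rho=q\frac{\mu^2}{R^2}\Big(\Gamma''(R)-\frac{\Gamma'(R)}R\Big)=U^p+O(q\mu^2R^{-N}).$$
By the table, $|\Gamma_1(R)|+R^{4-N}\le Cm^s$. For $r/3\le|x|\le r$, the functions $U,V$ are $O(\tau)$ and $\rho=O(\tau^p)$. Thus on $B$,
$$\tau\le CU,\qquad |v|\le C\tau,\qquad |\rho-U^p|\le C\tau U^{p-1}. \tag{8}$$
The same formulas show that the last two bounds persist after applying $q\partial_q$ or $\mu\nabla$. Note also that
$$\tau^2\int_BU^{p-1}+\int_{\mathbb R^N\setminus B}U^{p+1}\le C(m\mu)^N\log(1/\mu). \tag{9}$$

Let $E(q)=\int_B(\frac12\rho V-F(V))$. Expand around $U$, and use $\rho-U^p=-\Delta v-\lambda V$ and Green's formula. By (8) and (9),
$$E(q)=\beta-\frac\lambda2\int_BU^2+\frac12\Big[\int_{\partial B}(v\partial_\nu U-U\partial_\nu v)-\lambda\int_BUv\Big]+O\big((m\mu)^N\log(1/\mu)\big).$$

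For $N=5,6$, the bracket and $\int_{\mathbb R^N\setminus B}U^2$ are $O(q^2r^{4-N})=O(\mu^2m^{-2})$. Also $\int_{\mathbb R^N}U^2$ is a constant multiple of $q^{4/s}$.

For $N=4$, replace $U$ by $q|x|^{-2}$ and $v$ by $q\Gamma_1(|x|)$ in the bracket. The error is $O(\mu^3)$, and the result is $q^2$ times a number $O(\log m)$ independent of $q$. Moreover $\int_BU^2=\frac\omega2q^2(\log\frac r\mu-\frac12)+O(\mu^3)$.

All these errors obey the same bounds after applying $q\partial_q$. In every case, therefore,
$$\sum_iE(q_i)=m\beta-\omega\sum_i\Theta(q_i)+\text{negligible}. \tag{10}$$

### Step 2. The approximate solution

Let $U_i,V_i,\rho_i,Y_i,B_i$ be the objects of Step 1 with charge $q_i$, scale $\mu_i$ and centre $x_i$. Put $\Omega'=\Omega\setminus\bigcup B_i$ and
$$W=\sum_i\sigma_i\big(q_iG(\cdot,x_i)+Y_i\big),\qquad \Psi=W+w .$$
Then $W\in H^1_0$ and $TW=\sum\sigma_i(\rho_i+\Pi Y_i)$.

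On $B_i$ we have $\sigma_i\Psi=V_i+\hat g_i$, where $\hat g_i=g_i+\sigma_iw$ and
$$g_i=-q_iH(\cdot,x_i)+\sum_{j\ne i}\sigma_i\sigma_jq_jG(\cdot,x_j).$$
By (3), (4) and $s\ge2$, we have $|\hat g_i|\le C\tau$. The admissible variations of $\hat g_i(x_i+\cdot)$ are $O(\sqrt m\,\tau)$.

On $\Omega'$, put $S=q\sum_j|x-x_j|^{-s}$. Then $|W|\le CS$, and admissible variations of $W$ are $O(\sqrt m\,S)$. By (4), $S\le C\tau\,(m\min_j|x-x_j|)^{1-s}$ there. Since $(s-1)(p+1)\ge N$,
$$\int_{\Omega'}S^{p+1}\le Cm(m\mu)^N\log m,\qquad \int_{\Omega'}S\le Cmq. \tag{11}$$
In particular $\|\Psi\|_{p+1}^{p+1}\le Cm$.

Let $J_w(u)=J(u)+\frac12|\Pi u-w|^2$. The residual is $\mathcal E=J_w'(\Psi)=TW-F'(\Psi)$. Apart from the terms $\Pi Y_i$, it is $O(\tau U_i^{p-1})$ on $B_i$ and $O(S^p+\bar w^p)$ on $\Omega'$. The $L^{2N/(N+2)}(B_i)$ norm of $\tau U_i^{p-1}$ is $O(\varepsilon\log m)$. With (7), (11) and $N\le6$, this gives
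$$\|\mathcal E\|_*\le C\eta. \tag{12}$$

Say that a variation has *size $\Lambda$* if $|\dot q_i|\le\Lambda q$, $|\dot x_i|\le\Lambda\mu$ and $|\dot w|\le\Lambda\bar w$. Admissible variations have size $Cm^{-1/2}\mu^{-1}$. For a variation of size $\Lambda$,
$$\dot\Psi=\sigma_i\dot U_i+O(\Lambda\tau)\ \text{ and }\ |\dot U_i|\le C\Lambda U_i\ \text{ on }B_i,\qquad |\dot\Psi|\le C\Lambda(S+\bar w)\ \text{ on }\Omega'. \tag{13}$$
The differentiated form of (8) then gives
$$\|\dot{\mathcal E}\|_*\le C\Lambda\eta,\qquad \|\dot\Psi\|_{p+1}\le C\Lambda m^{1/(p+1)}. \tag{14}$$

### Step 3. Its energy

We have $J_w(\Psi)=\frac12\langle TW,W\rangle-\int F(\Psi)$, that is,
$$J_w(\Psi)=\sum_i\Big[E(q_i)-\frac12\int\rho_ig_i-\sigma_i\int\rho_iw+\frac{\sigma_i}2\int Y_i\,\Pi W+R_i\Big]-\int_{\Omega'}F(\Psi),$$
where $R_i=\int_{B_i}\big(\rho_i\hat g_i-F(V_i+\hat g_i)+F(V_i)\big)$.

By (7),
$$\int\rho_iw=\omega q_iw(x_i),\qquad \int\rho_ig_i=\omega q_ig_i(x_i)+\int Y_i(-\Delta-\lambda)g_i,$$
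and $\sum q_ig_i(x_i)=-I$. The functions $\Pi W$ and $(-\Delta-\lambda)g_i$ are given by elements of $\mathcal N$ of norm $O(mq)$. So the terms containing $Y_i$, and their admissible variations, total $O(m^2q^2\mu^2\log(1/\mu))$. They are negligible.

By (8), $|R_i|\le C\tau^2\int_{B_i}U_i^{p-1}$. Differentiating with $x-x_i$ held fixed, we see that an admissible variation multiplies this bound by at most $C\sqrt m$. So $\sum R_i$ is negligible, by (9) and (5).

The integral over $\Omega'$ and its admissible variations are bounded by a constant times
$$\sqrt m\int_{\Omega'}S^{p+1}+\bar w^{p+1}+\sqrt m\,\bar w^p\int_{\Omega'}S+m^{3/2}(m\mu)^N .$$
The last term accounts for the motion of the spheres $\partial B_i$. Every term is $o(\mu^2)$, by (11), (5) and the table.

With (10), it follows that $J_w(\Psi)$ has the expansion (6).

### Step 4. Linear theory

Choose $\zeta_l\in C_c^\infty(B_1(0))$, $0\le l\le N$, with $\int\zeta_lZ_{l'}=\delta_{ll'}$. Put $\zeta_{il}=\mu_i^{-(N+2)/2}\zeta_l((x-x_i)/\mu_i)$. We claim that
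$$\mathcal L(\phi,c)=\Big((T-F''(\Psi))\phi-\sum c_{il}\zeta_{il},\ \ \big(\textstyle\int\zeta_{il}\phi\big)_{il}\Big)$$
is an isomorphism $H_0^1\times\mathbb R^{m(N+1)}\to H^{-1}\times\mathbb R^{m(N+1)}$, with inverse bounded independently of $m$. The finite-dimensional factors carry the Euclidean norm. Since $\mathcal L$ is Fredholm of index zero, an a priori estimate suffices.

We use the Hardy inequality
$$\sum_in_i(\phi)^2\le C\|\phi\|^2,\qquad n_i(\phi)^2=\int_{B_i}\Big(|\nabla\phi|^2+\frac{\phi^2}{|x-x_i|^2}\Big). \tag{15}$$
To prove it, let $\psi=\sum_j|x-x_j|^{-3/2}$. This function is superharmonic because $N\ge4$. By (4), $-\Delta\psi/\psi\ge c|x-x_i|^{-2}$ on $B_i$. Now use $\int(-\Delta\psi/\psi)\phi^2\le\|\phi\|^2$.

On $B_i$,
$$|F''(\Psi)-pU_i^{p-1}|\le C\tau U_i^{p-2}\le C(m\mu)^2|x-x_i|^{-2}.$$
Also $F''(\Psi)\to0$ in $L^{N/2}(\Omega')$. By (15), replacing $F''(\Psi)$ by $\sum p\,1_{B_i}U_i^{p-1}$ changes $\mathcal L$ by $o(1)$ in operator norm. So suppose that
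$$T\phi-\sum_ip\,1_{B_i}U_i^{p-1}\phi-\sum c_{il}\zeta_{il}=-\Delta\phi_0,\qquad \int\zeta_{il}\phi=d_{il}, \tag{16}$$
with $\phi_0\in H_0^1$.

The analogous operator for one bubble on $\mathbb R^N$, built from $-\Delta-pU_1^{p-1}$ and the $\zeta_l$, is invertible. Indeed, for an element of its kernel, testing with the $Z_l$ gives $c=0$, and then the constraints give $\phi=0$. The bound for the inverse is invariant under scaling.

Take logarithmic cutoffs $\chi_i$ supported in $B_i$, equal to $1$ for $|x-x_i|\le\sqrt{\mu r}$, with $|\nabla\chi_i|\le o(1)|x-x_i|^{-1}$. For $\psi\in D^{1,2}(\mathbb R^N)$, test (16) with $\chi_i\psi$:
$$\begin{aligned}\Big\langle(-\Delta-pU_i^{p-1})(\chi_i\phi)-\sum_lc_{il}\zeta_{il},\psi\Big\rangle={}&\int\nabla\phi_0\cdot\nabla(\chi_i\psi)+\int(\lambda\phi-\Pi\phi)\chi_i\psi\\&+\int\nabla\chi_i\cdot(\phi\nabla\psi-\psi\nabla\phi).\end{aligned}$$
By the ordinary Hardy inequality, the right side is at most
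$$C\big(\|\nabla\phi_0\|_{L^2(B_i)}+r\|\lambda\phi-\Pi\phi\|_{L^2(B_i)}+o(1)n_i(\phi)\big)\|\psi\|.$$
Apply the one-bubble estimate, square, sum over $i$ and use (15):
$$\sum_i\|\chi_i\phi\|^2+|c|^2\le C(\|\phi_0\|^2+|d|^2)+o(1)\|\phi\|^2.$$

Next, $|x-x_i|^2U_i^{p-1}$ is bounded, and it is $o(1)$ where $\chi_i\ne1$. So (16), (15) and the invertibility of $T$ give
$$\|\phi\|^2\le C\Big(\|\phi_0\|^2+|c|^2+\sum_i\|\chi_i\phi\|^2\Big)+o(1)\|\phi\|^2.$$
These two inequalities prove the claim.

### Step 5. The correction

For $\|\phi\|\le1$, Hölder's inequality gives
$$\|J_w''(\Psi+\phi)-J_w''(\Psi)\|\le Cm^{\frac{p-2}{p+1}}\|\phi\|\le Cm^{1/4}\|\phi\|.$$
Since $m^{1/4}\eta\to0$, Step 4, (12) and the contraction principle give a unique small solution of
$$J_w'(\Psi+\phi)=\sum c_{il}\zeta_{il},\qquad \int\zeta_{il}\phi=0,\qquad \|\phi\|+|c|\le C\eta. \tag{17}$$
It is $C^1$ in the configuration by the implicit function theorem. Put $u=\Psi+\phi$. Since $u-\sigma_iU_i\to0$ in $L^{p+1}(B_i)$, the function $u$ changes sign.

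*Proof of (b).* We have
$$f-J_w(\Psi)=\langle\mathcal E,\phi\rangle+\tfrac12\langle T\phi,\phi\rangle-\int\big(F(\Psi+\phi)-F(\Psi)-F'(\Psi)\phi\big)=O(m^{2/N}\eta^2).$$
By (17), the variation of this difference is
$$\langle\dot{\mathcal E},\phi\rangle-\int\big(F'(\Psi+\phi)-F'(\Psi)-F''(\Psi)\phi\big)\dot\Psi-\sum c_{il}\int\dot\zeta_{il}\phi .$$
For a variation of size $\Lambda$ this is $O(\Lambda m^{2/N}\eta^2)$, by (14), (15) and $\frac{p-1}{p+1}=\frac2N$. By (5), the difference is negligible.

*Proof of (a).* Take the variation $\dot\mu_i=\sigma_i\mu_ic_{i0}$, $\dot x_i=\sigma_i\mu_i(c_{i1},\dots,c_{iN})$, $\dot w=0$. It has size $C|c|$. By (13) and (15),
$$\dot f=\sum c_{il}\Big(\int\zeta_{il}\dot\Psi-\int\dot\zeta_{il}\phi\Big)\ge|c|^2\big(1-C\sqrt m\,\varepsilon-C\eta\big).$$
So $c=0$ at a critical point, which means $J_w'(u)=0$. Then $0=\nabla_wf=w-\Pi u$, and hence $J'(u)=0$.

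*Proof of (c).* Differentiating $f$ in $w$ and testing (17) with $w$ gives $\langle\nabla_wf,w\rangle=-\int F'(u)w$. For $N=6$ we have, pointwise,
$$F'(u)w\ge\tfrac12|w(x)|^3-C|w(x)|(u-w)^2.$$
Step 2 gives $\|u-w\|_2^2=\|W+\phi\|_2^2=O(m^{-3})=o(\bar w^2)$. Since all norms on $\mathcal N$ are equivalent, (c) follows. ∎

## 4. Chains along a chord

For a chord $z=(P,Q)$, put
$$e=\frac{Q-P}{L},\qquad h=\frac Lm,\qquad d(x)=\min\{(x-P)\cdot e,\ (Q-x)\cdot e\}.$$
Choose a small compact neighbourhood $\mathcal U$ of $\mathcal S$ in $\partial\Omega\times\partial\Omega$. By transversality and compactness we may assume the following for all $z\in\mathcal U$:

- $z$ is a chord, and $|L-L_0|<L_0/10$;
- for a fixed $c_1>0$, the spindle $\mathcal C_z=\{x:\operatorname{dist}(x,\text{line }PQ)<\min(d(x),c_1)\}$ lies in $\Omega$, and $\operatorname{dist}(x,\partial\Omega)\ge c\,d(x)$ on it;
- if $N=4,5$, then $\int_{[P,Q]}w^2\ge c|w|^2$ for all $w\in\mathcal N$ (this uses (E));
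- $e$ and $-e$ differ by at most $\vartheta$ from the inner normals at $P$ and $Q$.

Shrinking $\mathcal U$ makes $\vartheta$ as small as we wish without changing the other constants.

Define
$$X_z=\Big\{\xi=(b,y)\in\mathbb R^m\times(\mathbb R^N)^m:\ \sum b_i=0,\ \ y_1,y_m\in\mathbb Re\Big\},$$
and set
$$q_i=q(1+b_i),\qquad x_i=P+h\big((i-\tfrac12)e+y_i\big). \tag{18}$$
Then $(z,q,\xi)$ are local coordinates on the *whole* space of charges and centres. Indeed, $q$ is the mean of the $q_i$, and the line through $x_1$ and $x_m$ determines $z$.

Extend $b$ and $y$ to $2m$-periodic sequences by
$$b_{1-i}=b_i,\qquad y_{1-i}=y_i-2(y_i\cdot e)e.$$
Formula (18) for $i\in\mathbb Z$, with signs $\sigma_i=(-1)^i$, then describes the repeated odd reflection of the chain in the faces of the slab $\{d>0\}$. We use the norm
$$|\xi|^2=\frac12\sum_{i=1}^{2m}\big(b_i^2+|y_{i+1}-y_i|^2\big).$$
Put $\hat\imath=\min(i,m+1-i)$. Since $y_0=-y_1$ and $y_{m+1}=-y_m$, the Cauchy–Schwarz inequality gives
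$$|y_i|\le\sqrt{2\hat\imath}\,|\xi|\qquad(1\le i\le m). \tag{19}$$

From now on $|\xi|\le2\delta$ with $\delta$ small, and constants are independent of $\delta$ and $\vartheta$. For large $m$ the centres satisfy (4), $d(x_i)\asymp h\hat\imath$, and $\mathcal C_z$ contains the ball of radius $ch\hat\imath$ about $x_i$. By (19), every variation with $|\dot\xi|\le1$ is admissible.

Define the energy of the periodic chain:
$$\Phi(\xi)=\frac12\sum_{i=1}^{2m}\sum_{n\ne0}(-1)^{n+1}\frac{(1+b_i)(1+b_{i+n})}{|ne+y_{i+n}-y_i|^s}.$$

**Lemma 4.** *The function $h^sq^{-2}I-\Phi$ is $O(\log m)$. Its gradient on $X_z$ has norm at most $C(\vartheta+m^{-1/2}\log m)$.*

*Proof.* Let $x^*$ be the reflection of $x'$ in the face of the slab through $P$. The Green function of the slab is
$$G_z(x,x')=\sum_{n\in\mathbb Z}\big(|x-x'-2nLe|^{-s}-|x-x^*-2nLe|^{-s}\big).$$
The kernel $K=G_0-G_z$ is symmetric and harmonic in each variable on $\mathcal C_z$. We claim that there
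$$|K(x,x')|\le C\big(\vartheta+d(x)+d(x')\big)\big(d(x)+d(x')\big)^{-s}. \tag{20}$$

If $d(x')$ is bounded below, $K$ is bounded and (20) holds. Otherwise we may assume that $x'$ is near $P$, so that $\operatorname{dist}(x^*,\Omega)\ge c\,d(x')$. For $x\in\partial\Omega$ we have
$$|x-x'|\asymp|x-x^*|\asymp|x-P|+d(x'),\qquad |(x-P)\cdot e|\le\vartheta|x-P|+C|x-P|^2,$$
and $|x-x^*|^2-|x-x'|^2=4d(x')\,(x-P)\cdot e$. Therefore
$$\big|G_0(x,x')-|x-x'|^{-s}+|x-x^*|^{-s}\big|\le C(\vartheta+d(x'))\,|x-x^*|^{-s}$$
on $\partial\Omega$, and hence in $\Omega$ by the maximum principle. For $x\in\mathcal C_z$, the other terms of $G_z$ have bounded sum and $|x-x^*|\ge d(x)+d(x')$. This proves (20).

If $G$ and $H$ are replaced in $I$ by $G_z$ and $|x-x'|^{-s}-G_z$, the result is exactly $q^2h^{-s}\Phi$. Thus
$$\begin{aligned}I-q^2h^{-s}\Phi={}&-\sum_{i,j}\sigma_i\sigma_jq_iq_jK(x_i,x_j)-\sum_{i\ne j}\sigma_i\sigma_jq_iq_jD(x_i,x_j)\\&+\sum_jq_j^2(H-H_0)(x_j,x_j).\end{aligned}$$
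Put $M_j=\vartheta/\hat\jmath+m^{-1}\log m$. By (20), interior gradient estimates and $s\ge2$,
$$h^s\sum_i\big(|K|+h\hat\jmath\,|\nabla_{x'}K|\big)(x_i,x_j)\le C\sum_i\Big(\frac{\vartheta}{(\hat\imath+\hat\jmath)^2}+\frac h{\hat\imath+\hat\jmath}\Big)\le CM_j.$$
By (2) and (3), the terms with $D$ and $H-H_0$ obey the same bound. So the function in the lemma is at most $C\sum M_j\le C\log m$ in absolute value. Its variation is at most
$$C\sum_j\big(|\dot b_j|+|\dot y_j|/\hat\jmath\big)M_j\le C\big(\vartheta+m^{-1/2}\log m\big)|\dot\xi|,$$
by the Cauchy–Schwarz inequality and (19). ∎

## 5. Uniform nondegeneracy of the chain

Put
$$a=\sum_{n\ne0}(-1)^{n+1}|n|^{-s}>0,\qquad \kappa=\frac4s-1\in[0,1].$$

**Lemma 5.** *On $X_z$, uniformly in $m$,*
$$\Phi(\xi)=am+O(|\xi|^2),\qquad \nabla\Phi(\xi)-2a\kappa\,(b,0)=2A\xi+O(|\xi|^2),$$
*where $A$ is symmetric and $\|A\|+\|A^{-1}\|\le C$.*

*Proof.* Write $\Delta_ny_i=y_{i+n}-y_i$. The $(i,n)$ term of $\Phi$ is $\pm|n|^{-s}$ times one of two fixed smooth functions of $(b_i,b_{i+n},\Delta_ny_i/n)$. Over one period, each of these three sequences has $\ell^2$ norm at most $\sqrt2|\xi|$. Since $\sum|n|^{-s}<\infty$, the second and third derivatives of $\Phi$ are bounded independently of $m$. Also $\Phi(0)=am$, and $\nabla\Phi(0)=0$ because $\sum_ib_i=0$ and $\sum_i\Delta_ny_i=0$. It remains to bound $A^{-1}$.

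Write $y=y^\parallel e+y^\perp$. The quadratic part of $\Phi$ is
$$\frac12\sum_{i=1}^{2m}\sum_{n\neq0}\frac{(-1)^{n+1}}{|n|^s}\Big[b_ib_{i+n}-s(b_i+b_{i+n})\frac{\Delta_ny_i^\parallel}n+\frac{s(s+1)(\Delta_ny_i^\parallel)^2-s|\Delta_ny_i^\perp|^2}{2n^2}\Big].$$
Introduce the even $C^2$ function
$$\gamma(\theta)=\sum_{n\ne0}(-1)^{n+1}\frac{1-\cos n\theta}{|n|^{s+2}},\qquad \gamma''(0)=a,$$
and put $\ell(\theta)=2\sin(\theta/2)$. Take the discrete Fourier transform $\mathcal F$ on $\mathbb Z/2m$. Up to a constant factor, our norm is the $\ell^2$ norm of $(\mathcal Fb,\ \mathrm i\ell\,\mathcal Fy^\parallel,\ \ell\,\mathcal Fy^\perp)$. In these variables, the form $\langle A\xi,\xi\rangle$ has symbol
$$\mathsf M(\theta)=\begin{pmatrix}\gamma''-a\kappa&-s\gamma'/\ell\\-s\gamma'/\ell&s(s+1)\gamma/\ell^2\end{pmatrix}$$
on the first two components, and $-s\gamma/\ell^2$ on the third. Both symbols extend continuously to $[-\pi,\pi]$.

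Writing $n^{-s}$ as a Laplace transform and summing the Poisson kernel gives, for $|\theta|<\pi$,
$$\gamma''(\theta)=\frac1{(s-1)!}\int_0^\infty t^{s-1}\Big(1-\frac{\sinh t}{\cosh t+\cos\theta}\Big)dt .$$
So $\gamma''$ is strictly decreasing on $[0,\pi]$. Since $\gamma'(0)=\gamma'(\pi)=0$, we get $\gamma'>0$ on $(0,\pi)$, $\gamma>0$ on $(0,\pi]$, and $\gamma''(\pi)<0$. Moreover, for $0<\theta\le\pi$,
$$\gamma'(\theta)^2=2\int_0^\theta\gamma'\gamma''>2\gamma(\theta)\gamma''(\theta).$$
Because $\kappa\ge0$ and $s\ge2$, it follows that
$$\ell^2\det\mathsf M\le s(s+1)\gamma\gamma''-s^2\gamma'^2<-\frac{s(s-1)}2\gamma'^2\le0\qquad\text{on }(0,\pi].$$
At the origin, $\det\mathsf M(0)=a^2s\big(\frac12(s+1)(1-\kappa)-s\big)<0$. Hence $\mathsf M^{-1}$ is bounded on $[-\pi,\pi]$.

The form in $(b,y^\parallel)$ is therefore uniformly invertible on periodic sequences of mean zero. It is invariant under the isometric involution $(b_i,y_i^\parallel)\mapsto(b_{1-i},-y^\parallel_{1-i})$. So it is uniformly invertible on the fixed space of this involution, which is the $(b,y^\parallel)$ part of $X_z$.

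Finally, $-s\gamma/\ell^2\le-c$. The form in $y^\perp$ is thus uniformly negative definite, and remains so under the constraint $y^\perp_1=y_m^\perp=0$. ∎

The next lemma is needed only when $\lambda$ is an eigenvalue and $N=4,5$. Let $x_i^0=P+h(i-\frac12)e$, and define $\mathcal B:\mathcal N\to X_z$ by
$$\langle\mathcal B\tilde w,\xi\rangle=m^{-1/2}\sum_{i=1}^m\sigma_ib_i\tilde w(x_i^0).$$

**Lemma 6.** *Let $N=4,5$.*

*(i) The symmetric operator of the form $\langle A\xi,\xi\rangle-2\langle\mathcal B\tilde w,\xi\rangle$ on $X_z\oplus\mathcal N$ and its inverse are bounded uniformly for large $m$.*

*(ii) For $|\tilde w|\le1$, the function*
$$m^{-1/2}\sum_{i=1}^m\sigma_i(1+b_i)\tilde w(x_i)-\langle\mathcal B\tilde w,\xi\rangle$$
*and its gradient in $(\xi,\tilde w)$ are $O(m^{-1/2})$.*

*Proof.* (i) The vector $\mathcal B\tilde w$ has $y=0$. Its $b$-component is $m^{-1/2}\sigma_i\tilde w(x_i^0)$ minus its mean, and the mean is $O(m^{-3/2}|\tilde w|)$. By Riemann sums and (E), $|\mathcal B\tilde w|\asymp|\tilde w|$.

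Since $\tilde w(P)=\tilde w(Q)=0$, the periodic extension satisfies $b_{i+1}+b_i=O(m^{-3/2}|\tilde w|)$ for all $i\in\mathbb Z$. So its Fourier mass concentrates at $\theta=\pm\pi$, where $\mathsf M$ is diagonal. Hence
$$A\mathcal B\tilde w=-a_1\mathcal B\tilde w+o(|\tilde w|),\qquad a_1=a\kappa-\gamma''(\pi)>0.$$
The Schur complement $-\mathcal B^*A^{-1}\mathcal B=a_1^{-1}\mathcal B^*\mathcal B+o(1)$ is uniformly positive definite. This proves (i).

(ii) The function is $m^{-1/2}$ times
$$\sum\sigma_i\tilde w(x_i)+\sum\sigma_ib_i\big(\tilde w(x_i)-\tilde w(x_i^0)\big).$$
It is linear in $\tilde w$, so it suffices to bound both sums and their $\xi$-gradients by $C$. The first sum is bounded by pairing consecutive terms. The same pairing and (19) bound its variation by
$$Ch\Big(\sum|\dot y_{i+1}-\dot y_i|+\max|\dot y_i|\Big)\le C|\dot\xi|.$$
For the second sum, use $\sum|b_i|\le\sqrt m\,|\xi|$ and $|x_i-x_i^0|\le Cm^{-1/2}|\xi|$, and the same bounds for the variations. ∎

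## 6. Proof of Theorem 1

### A topological lemma

**Lemma 7.** *Let $\mathcal U$ be a compact subset of a smooth manifold. Let $\mathcal D\to\mathcal U$ be a fibre product of finitely many closed disc bundles of smooth Euclidean vector bundles, each labelled $+$ or $-$. Let $f$ be $C^1$ near $\mathcal D$. Assume that wherever one factor lies on its boundary sphere, the radial derivative of $f$ in that factor is nonzero and has the sign of the label.*

*Let $\Sigma_z$ be the critical set of $f|_{\mathcal D_z}$. Suppose there are $z_0\in\mathcal U$ and $f_0\in\mathbb R$ such that $f<f_0$ on $\Sigma_{z_0}$ and $f>f_0$ on $\Sigma_z$ for all $z\in\partial\mathcal U$. Then $f$ has a critical point in the interior of $\mathcal D$. The same holds with both inequalities reversed.*

*Proof.* The reversed case follows by passing to $-f$ and exchanging the labels. Suppose there is no interior critical point, and let $\mathcal D^-$ be the union of the faces labelled $-$.

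Near a point outside all the sets $\Sigma_z$, take a smooth vertical approximation to minus the fibre gradient. It decreases $f$, points strictly inward on the $+$ faces, and points strictly outward on the $-$ faces. A point of some $\Sigma_z$ with $f\le f_0$ lies in the interior of $\mathcal D$. Near such a point take any smooth field that decreases $f$.

A partition of unity gives a field near the compact set $\mathcal D\cap\{f\le f_0\}$ that strictly decreases $f$, crosses the faces as above, and is vertical near $\partial\mathcal U$. Every trajectory starting in this set reaches $\mathcal D^-$, at a time that depends continuously on the starting point.

In the same way, a vertical field on $\mathcal D_{z_0}\cap\{f\ge f_0\}$ deforms $\mathcal D_{z_0}$ into $\{f\le f_0\}\cup\mathcal D^-$. Together, the two flows deform $\mathcal D_{z_0}$ into $\mathcal D^-$ while keeping $\mathcal D^-_{z_0}$ fixed. So the restriction map
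$$H^*(\mathcal D,\mathcal D^-;\mathbb Z_2)\to H^*(\mathcal D_{z_0},\mathcal D^-_{z_0};\mathbb Z_2)$$
is zero. This is impossible, because the Thom class of the sum of the $-$ bundles restricts to a generator. ∎

### The parameter set

Define $q=q(z,t)$ by
$$h^sk(q)=a(1-t),\qquad |t|\le\delta. \tag{21}$$
Then $q$ increases with $t$, and its scale $\mu$ lies in the range required in Section 3.

- If $N=4,5$, write $w=qh^{-s}m^{-1/2}\tilde w$ and $\Xi=(\xi,\tilde w)$. Let $\mathcal A$ be the operator of Lemma 6(i).
- If $N=6$, put $\Xi=\xi$ and $\mathcal A=A$, and keep $w$ as a separate variable.

Split $\Xi=\Xi_++\Xi_-$ along the positive and negative spectral subspaces of $\mathcal A$. These depend smoothly on $z$. Let $\mathcal D\to\mathcal U$ have the factors
$$|t|\le\delta\ \ (+),\qquad |\Xi_+|\le\delta\ \ (+),\qquad |\Xi_-|\le\delta\ \ (-),$$
and, if $N=6$, the further factor $|w|\le\bar w$ $(-)$. We apply Lemma 7 to the function $f$ of Proposition 3. The sign on the last face is Proposition 3(c).

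### The faces $|\Xi_\pm|=\delta$

Fix $z$ and $t$, and divide (6) by $\frac\omega2q^2h^{-s}\asymp\varepsilon$. Since $\mu^2\le C\varepsilon$, the negligible term has gradient $o(1)$.

By (21), the derivative of the $\Theta$ term with respect to $b_i$ is
$$-2h^s(1+b_i)k(q_i)=-2a(1-t)(1+b_i)^\kappa+O(h^2|b_i|). \tag{22}$$
Constant sequences are orthogonal to $X_z$. So the gradient of this term is $-2a\kappa(b,0)+O(\delta^2)+o(1)$.

For $N=4,5$, the last term of (6) becomes $-2m^{-1/2}\sum\sigma_i(1+b_i)\tilde w(x_i)$, to which Lemma 6(ii) applies. For $N=6$, its $\xi$-gradient is $O(\sqrt m\,\bar w)=o(1)$. With Lemmas 4 and 5 we obtain
$$\frac{\nabla_\Xi f}{\frac\omega2q^2h^{-s}}=2\mathcal A\,\Xi+O(\delta^2+\vartheta)+o(1).$$
On $|\Xi_\pm|=\delta$ we have $\pm\langle\mathcal A\Xi,\Xi_\pm\rangle\ge c\delta^2$. Fix $\delta$ small, then shrink $\mathcal U$ so that $\vartheta\le\delta^2$. For all large $m$, the radial derivatives on these faces have the required signs.

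### The faces $t=\pm\delta$

Differentiate in $q$, keeping $z$ and the other fibre coordinates fixed. The variation $q\partial_q$ is admissible. The term $I$ is exactly quadratic in $q$. For $N=4,5$ the last term of (6) is also exactly quadratic in $q$, and it is $O(\varepsilon)$. For $N=6$ it is linear in $q$ and is $O(mq\bar w)=o(\mu^2)$.

Lemmas 4 and 5, formula (22), and $\sum(1+b_i)^{4/s}=m+O(1)$ now give
$$q\,\partial_qf=\omega q^2h^{-s}m\,\big(at+o(1)\big). \tag{23}$$
This is the required sign at $t=\pm\delta$.

### Comparing fibres

On $\Sigma_z$ we have $q\partial_qf=0$, so $t=o(1)$ by (23). Subtracting $\frac12q\partial_qf$ from (6) cancels the quadratic terms exactly. Hence, on $\Sigma_z$,
$$f-m\beta=\omega\sum_i\Big(\tfrac12q_i\Theta'(q_i)-\Theta(q_i)\Big)+o(m\mu^2).$$
The function $\frac12q\Theta'-\Theta$ vanishes at $0$ and has derivative $\frac12q^2k'(q)$. It is therefore a negative multiple of $q^{4/s}$, with a coefficient independent of $m$. So for some $c_2>0$,
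$$f=m\beta-(c_2+o(1))\,m\mu^2\qquad\text{on }\Sigma_z. \tag{24}$$
By (21) with $t=o(1)$, on $\Sigma_z$ we also have
$$\log\frac1\mu=\Big(\frac{2a}\lambda+o(1)\Big)\frac{m^2}{L(z)^2}\quad(N=4),\qquad \mu=(c_3+o(1))\Big(\frac{L(z)}m\Big)^{\frac{N-2}{N-4}}\quad(N=5,6),$$
with $c_3>0$. All these estimates are uniform in $z\in\mathcal U$.

Take $z_0\in\mathcal S$, and suppose first that $L<L_0$ on $\mathcal U\setminus\mathcal S$. Then $\max_{\partial\mathcal U}L<L_0$, with a margin independent of $m$. By (24) and the formulas for $\mu$, for large $m$ all values of $f$ on $\Sigma_{z_0}$ lie strictly below all its values on $\bigcup_{z\in\partial\mathcal U}\Sigma_z$. Both sets are compact, so some level $f_0$ separates them. If instead $L>L_0$ on $\mathcal U\setminus\mathcal S$, the inequalities are reversed.

In either case Lemma 7 gives an interior critical point of $f$. Our parameters are local coordinates on the space of configurations, so Proposition 3 gives a sign-changing solution $u_m$ of (1). By (24), $J(u_m)=m\beta+o(1)$. ∎
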